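\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\St}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fl}[1]{\lfloor#1\rfloor}
\newcommand{\ce}[1]{\lceil#1\rceil}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Fluctuations of activated random walk]
{Density fluctuations of stationary\\ activated random walk in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{activated random walk, self-organized criticality, critical
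exponent, avalanche, mixing time, least action principle}
\subjclass[2020]{60K35, 82C22}

\begin{abstract}
We consider activated random walk on an interval of $n$ sites, with
particles added one at a time and lost at the two ends. For every sleep
rate we prove that the number of particles in the stationary state is
within $n^{1/2+o(1)}$ of $\rho_cn$, where $\rho_c$ is the critical density.
The best previous bound was $o(n)$. It follows that an avalanche reaches
distance $m$ with probability at least $m^{-1/2-\e}$ once $m$ exceeds a
power of $\log n$, and that a stationary state is forgotten after
$n^{1/2+o(1)}$ additions. Johnson, Junge and Meisel raised the problem of
bounding any one of these three exponents strictly below $1$. We also show
that the cutoff window of the chain is at most $n^{1/2+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction and results}

Activated random walk is a conservative system of particles that are either
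active or asleep. Active particles perform independent simple symmetric
random walks at rate $1$. A particle that is alone at its site falls asleep
at rate $\lambda\in(0,\infty)$, and it wakes up when another particle
arrives. On $\Z$ there is a critical density $\rho_c=\rho_c(\lambda)$, the
same for all ergodic initial configurations of active particles. Below
$\rho_c$ the system fixates locally and above $\rho_c$ it stays active
\cite{RS,RSZ}. See \cite{Rolla} for a survey.

The model is a candidate for self-organized criticality. If particles are
added slowly to a finite interval and removed at its ends, the system is
expected to settle in a state with the density and the power laws of the
critical point \cite{LS}. The statement about the density is a theorem.
Hoffman, Johnson and Junge \cite{HJJ} proved that the stationary state on
$n$ sites holds $\rho_cn+o(n)$ particles, and Forien \cite{Forien} gave a
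second proof. Cutoff after $\rho_cn+o(n)$ additions was proved in
\cite{HJJM}.

Less is known about the power laws. Johnson, Junge and Meisel
\cite[Section~1.4]{JJM} describe three exponents. The stationary particle
number should differ from $\rho_cn$ by about $n^\alpha$. An added particle
should disturb more than $m$ sites with probability about $m^{-\beta}$. A
stationary state should be forgotten after about $n^\gamma$ additions. They
conjecture that $\alpha=\beta=\gamma$. Their estimates for the three
quantities are $o(n)$, $\omega(1/m)$ and $o(n)$, and they leave open the
problem of bounding any of the exponents strictly below $1$.

We bound all three by $1/2$, for every $\lambda$. This value is not expected
to be sharp. Simulations of the stochastic sandpile, which is believed to
have the same exponents, give $\beta\approx0.26$ \cite{HPC}. In particular
we do not prove the hyperuniformity conjecture of \cite{LS}, according to
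which the variance of the particle number is $o(n)$. Our bound on the
variance is $n^{1+o(1)}$.

The proof compares the particle number with a last-passage value. The paths
in this variational problem are a variant of the layer percolation of
\cite{HJJ}, with one added freedom: a path may leave a negative amount of
mass at a site. The least action principle survives this relaxation, as it
does for the abelian sandpile \cite{FLP}. The relaxed paths can be steered
and joined at a small cost. Together with a shear invariance, this bounds
the increments of a martingale that reveals the sites block by block, in the
manner of Kesten's argument for first-passage percolation \cite{Kesten}.
Better fluctuation bounds make the steering cheaper, and iteration drives
the exponent down to $1/2$.

\subsection{The driven chain and its stationary state}

Fix $\lambda\in(0,\infty)$ and let $V=\{1,\dots,n\}$. A configuration $\eta$
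puts at each site of $V$ either one sleeping particle or some number of
active ones. We write $\eta(x)$ for the number of particles at $x$, asleep
or not, and $\eta(I)=\sum_{x\in I}\eta(x)$. A configuration without sleeping
particles is called \emph{active}. The configuration $\one$ has one active
particle at each site. To form $\eta+\delta_x$, add an active particle at
$x$ and wake the particle sleeping there, if there is one.

Give each site a stack of instructions. All instructions are independent,
and each one is \emph{left}, \emph{right} or \emph{sleep} with probabilities
proportional to $1/2$, $1/2$ and $\lambda$. A site that holds an active
particle may read its next instruction. A jump instruction sends one
particle to the indicated neighbor. A sleep instruction puts the particle
to sleep if it is alone and otherwise has no effect. Particles that leave
$V$ are removed. Almost surely no active particle remains after finitely
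many readings. The resulting configuration is the \emph{stabilization}
$\St\eta$.

We use two standard properties \cite{RS,Rolla}. The number of instructions
read at each site, and hence $\St\eta$, does not depend on the order of the
readings (the abelian property). These numbers do not decrease if particles
of $\eta$ are woken or new ones are added (monotonicity).

The driven chain is defined by
$\sigma_t=\St(\sigma_{t-1}+\delta_{d_t})$, with fresh instructions at each
step. The driving sites $d_t$ are independent of $\sigma_0$ and of the
instructions. The driving is \emph{central} if $d_t=\ce{n/2}$ for all $t$,
and \emph{uniform} if the $d_t$ are i.i.d.\ uniform on $V$. Levine and Liang
\cite{LL} proved that the law $\pi_n$ of $\St\one$ is the stationary
distribution, whatever the driving sites are. By the abelian property,
\begin{equation}\label{exact}
\St\eta\ \text{ has law $\pi_n$ for every active configuration $\eta\ge\one$.}
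\end{equation}
The density theorem \cite{HJJ,Forien} gives
\begin{equation}\label{density}
\lim_{n\to\infty}n^{-1}\bE[(\St\one)(V)]=\rho_c.
\end{equation}
We need \eqref{density} only to identify our limiting constant with
$\rho_c$.

\begin{theorem}\label{densthm}
For every $\e>0$ there exist constants $0<c,C<\infty$, depending only on
$\e$ and $\lambda$, such that the following holds for all $n$ when $\sigma$
has law $\pi_n$.

{\rm(a)} The total particle number satisfies
\[
\bP\bigl\{\abs{\sigma(V)-\rho_cn}>n^{1/2+\e}\bigr\}\le Ce^{-n^c}.
\]

{\rm(b)} For every interval $I\subseteq V$ of $m$ sites,
\[
\bP\bigl\{\abs{\sigma(I)-\rho_cm}>m^{1/2+\e}\bigr\}\le Cn^8e^{-m^c}.
\]
\end{theorem}

Part (a) controls both the random fluctuation of $\sigma(V)$ and the
distance of its mean from $\rho_cn$. It says that $\alpha\le1/2$.

\subsection{Avalanches and mixing}

Say that $\eta$ \emph{visits} $x$ if at least one instruction is read at $x$
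in the stabilization of $\eta$. Let $\sigma$ have law $\pi_n$ and let $X_n$
be the largest distance from $\ce{n/2}$ to a site visited by
$\sigma+\delta_{\ce{n/2}}$. The avalanche visits more than $X_n$ sites.

\begin{theorem}\label{avthm}
For every $\e>0$ there exists $C=C(\e,\lambda)<\infty$ such that
\[
\bP\{X_n\ge m\}\ge m^{-1/2-\e}
\]
whenever $n\ge C$ and the integer $m$ satisfies $(\log n)^C\le m\le n/2-1$.
\end{theorem}

Let $\Delta_t(\sigma)$ be the total variation distance between $\pi_n$ and
the law of $\sigma_t$ when $\sigma_0=\sigma$.

\begin{theorem}\label{mixthm}
Let the driving be central or uniform. For every $\e>0$ there exist
constants $0<c,C<\infty$, depending only on $\e$ and $\lambda$, such that
the following holds for all $n$.

{\rm(a)} If $t\ge n^{1/2+\e}$ then
$\sum_\sigma\pi_n(\sigma)\Delta_t(\sigma)\le Ce^{-n^c}$.

{\rm(b)} If $t\ge\rho_cn+n^{1/2+\e}$ then
$\max_\sigma\Delta_t(\sigma)\le Ce^{-n^c}$. If $t\le\rho_cn-n^{1/2+\e}$ then
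$\max_\sigma\Delta_t(\sigma)\ge1-Ce^{-n^c}$.
\end{theorem}

Thus $\beta\le1/2$ and $\gamma\le1/2$ if these exponents exist. The main
work goes into Theorem \ref{densthm}(a). The passage from there to
subintervals and avalanches follows \cite{JJM}, and the proof of Theorem
\ref{mixthm} uses a mixing criterion from \cite{HJJM}. These arguments are
short and we include them.

\subsection*{Notational conventions}
Intervals such as $[a,b]$ and $(a,b]$ consist of integers. The constants
$0<c,C<\infty$ depend only on $\lambda$ and on the exponents named in the
statement at hand, and their values vary. An event is \emph{likely at scale
$t$} if its complement has probability at most $Ce^{-t^c}$, uniformly in all
other parameters. \emph{Likely} alone means likely at scale $n$. An
intersection of polynomially many likely events is likely, and so is an
event that is likely at a scale $t\ge n^{1/2}$. In proving such statements we
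may take the scale large. Total variation distance is denoted by
$\norm{\,\cdot\,}$.

\section{Paths through the instruction stacks}\label{pathsec}

This section sets up the variational problem and collects its elementary
properties.

As the stack at $x$ is read, the pair $(\ell,r)$ that counts the left and
the right jumps traces an up-right lattice path $\Gamma_x$ from $(0,0)$. We
call it the \emph{staircase} at $x$. Put $\xi_x(\ell,r)=1$ if a sleep
instruction occurs while the counts equal $(\ell,r)$, and $\xi_x(\ell,r)=0$
otherwise. Column $j$ of the staircase has the form
\[
\{(j,r):R_x(j)\le r\le R_x(j+1)\},\qquad R_x(0)=0.
\]
Seen from their lowest points, the columns with their marks $\xi_x$ are
i.i.d. The increment $R_x(j+1)-R_x(j)$ equals $k\ge0$ with probability
$2^{-k-1}$, so it has mean $1$. Extend the i.i.d.\ sequence of columns to
all $j\in\Z$, and take such a staircase independently for every $x\ge1$.
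Then $R_x:\Z\to\Z$ is nondecreasing, and for each $j$ the marked staircase
$\Gamma_x-(j,R_x(j))$ has the law of $\Gamma_x$. Let $\cF_x$ be generated by
the marked staircases at $1,\dots,x$.

Let $\eta$ be an active configuration. A family of points
$(\ell_x,r_x)\in\Gamma_x$ with $\ell_x\ge0$, $x\in V$, is \emph{stable for
$\eta$} if, with $r_0=\ell_{n+1}=0$,
\begin{equation}\label{stable}
\eta(x)+r_{x-1}+\ell_{x+1}-\ell_x-r_x\le\xi_x(\ell_x,r_x)
\qquad\text{for all $x\in V$.}
\end{equation}
The left-hand side is allowed to be negative. Here is the least action
principle in this form.

\begin{lemma}\label{least}
The jump counts of the stabilization of $\eta$ are stable for $\eta$, and
they are coordinatewise below every other stable family.
\end{lemma}

\begin{proof}
For the true counts the left-hand side of \eqref{stable} is $(\St\eta)(x)$.
If this equals $1$ then the last instruction read at $x$ was a sleep, so the
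mark is $1$.

Now take any stable family. Suppose the counts of the stabilization exceed
it, and consider the first jump at which this happens, say from $x$. During
a period that ends with this jump the counts at $x$ equal $(\ell_x,r_x)$. By
\eqref{stable}, site $x$ holds at most $\xi_x(\ell_x,r_x)$ particles
throughout the period. Since a particle jumps, the mark is $1$. So a sleep
instruction was read at $x$ during the period, and the single particle there
fell asleep. No second particle arrived to wake it, which contradicts the
jump.
\end{proof}

We rewrite \eqref{stable} in terms of $p_x=\ell_{x+1}$ and the net leftward
flow $h_x=\ell_{x+1}-r_x$, and discard the boundary and sign conditions. An
\emph{$\eta$-path} on $[a,b]$ is a sequence of \emph{states}
$(p_x,h_x)\in\Z^2$, $a\le x\le b$, such that for $a<x\le b$
\begin{equation}\label{path}
q_x:=(p_{x-1},\,p_x-h_x)\in\Gamma_x
\quad\text{and}\quad
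\eta(x)+h_x-h_{x-1}\le\xi_x(q_x).
\end{equation}
Its \emph{mass} is $\eta((a,b])+h_b-h_a$. Let $K^\eta_{a,b}(z)$ be the
largest mass of an $\eta$-path on $[a,b]$ with initial state $z$, and call
a maximizer \emph{optimal}. A step contributes at most $1$ to the mass and
can always be chosen to contribute $0$. Hence $0\le K^\eta_{a,b}(z)\le b-a$.

When $\eta\equiv1$ we omit it from the terminology and the notation. Along a
path $h_x$ is then nonincreasing, and we call $h_a-h_b$ the \emph{drop}. An
optimal path has drop at most $b-a$. Abbreviate $K_n=K_{0,n}(0,0)$.

The next two lemmas have counterparts for layer percolation in \cite{HJJ}.
The first is the shear invariance.

\begin{lemma}\label{shear}
For fixed $a\le b$, $\eta$ and $w\in\Z^2$, the random fields
$(K^\eta_{a,b}(z+w))_{z\in\Z^2}$ and $(K_{0,b-a}(z))_{z\in\Z^2}$ have the
same law.
\end{lemma}

\begin{proof}
Let $(p^*_a,h^*_a)=w$, and for $a<x\le b$ set
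\[
h^*_x=h^*_{x-1}+1-\eta(x),\qquad p^*_x=R_x(p^*_{x-1})+h^*_x.
\]
Since $p^*_{x-1}$ is $\cF_{x-1}$-measurable, the marked staircases
$\Gamma^*_x=\Gamma_x-(p^*_{x-1},R_x(p^*_{x-1}))$ are i.i.d.\ with the
original law. Subtraction of $(p^*_x,h^*_x)$ maps the $\eta$-paths for
$\Gamma$ bijectively onto the paths for $\Gamma^*$, and it preserves the
mass contributed by each step.
\end{proof}

Follow an optimal path on $[0,n]$ by an optimal path from its endpoint.
Independence and Lemma \ref{shear} give $\bE K_{n+m}\ge\bE K_n+\bE K_m$.
Consequently
\begin{equation}\label{defrho}
\rho:=\lim_{n\to\infty}\frac{\bE K_n}n=\sup_n\frac{\bE K_n}n\in[0,1].
\end{equation}
In Section \ref{denssec} we find that $\rho=\rho_c$.

To locate the positions $p_x$ of a path we use sequences of the form
\begin{equation}\label{coast}
Z_x=R_x(Z_{x-1})+g_x,\qquad a<x\le b,
\end{equation}
where $Z_a$ and the $g_x$ are deterministic integers. The zero sequence is
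one of them. By \eqref{path},
\begin{equation}\label{compare}
p_x\ge R_x(p_{x-1})+h_x
\quad\text{and}\quad
p_x+1\le R_x(p_{x-1}+1)+h_x+1.
\end{equation}
As $R_x$ is nondecreasing, deterministic bounds on the flows trap a path
between two sequences \eqref{coast}, however the path was selected. The
difference of two such sequences behaves like a critical branching process
with migration.

\begin{lemma}\label{gap}
Let $Z$ and $Z'$ be two sequences \eqref{coast}, with $b-a\le t$ and
$t\ge1$. Put $Y_x=Z_a-Z'_a+\sum_{y\in(a,x]}(g_y-g'_y)$ and assume that
$\abs{Y_x}\le W$ on $[a,b]$. Then for $0<s\le W$,
\[
\bP\Bigl\{\max_{a\le x\le b}\abs{Z_x-Z'_x-Y_x}\ge s\Bigr\}
\le2\exp\Bigl(-\frac{cs^2}{tW}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $L_x=Z_x-Z'_x-Y_x$. Given $\cF_{x-1}$, the increment $L_x-L_{x-1}$ is,
up to its sign, a sum of $\abs{Z_{x-1}-Z'_{x-1}}$ independent centered
geometric variables. Each has moment generating function at most
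$e^{C_0\theta^2}$ for $\abs\theta\le1/2$, with an absolute constant
$C_0\ge1$. Let $T$ be the first $x$ with $\abs{L_x}\ge s$. Up to time $T$
there are at most $2W$ summands per step. So
$\exp\{\pm\theta L_{x\wedge T}-2C_0\theta^2W(x-a)\}$ are supermartingales.
Take $\theta=s/(4C_0tW)$ and apply Markov's inequality.
\end{proof}

For a first application, let $b-a\le t$ and consider the paths on $[a,b]$
from $(0,0)$ with drop at most $t^2$. By \eqref{compare} they lie between
the sequence with $Z_a=0$, $g_x=-t^2$ and the sequence with $Z_a=1$,
$g_x=1$. Lemma \ref{gap} with $Z'=0$ and $s=W=2t^3$ shows that it is likely
at scale $t$ that
\begin{equation}\label{box}
\text{all these paths stay in the box }[-4t^3,4t^3]\times[-t^2,0].
\end{equation}

The last lemma of the section says that a path that overtakes another one
can switch over to it. It is a version of the familiar fact that the
minimum of two supersolutions is a supersolution, and it relies on the
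inequality in \eqref{path}.

\begin{lemma}\label{splice}
Let $a<b\le n$. Let $(p_x,h_x)$ be a path on $[a,n]$ and $(p'_x,h'_x)$ a
path on $[a,b]$ such that $p'_a<p_a$ and $p'_b\ge p_b$. Then there is a path
on $[a,n]$ from $(p'_a,h'_a)$ whose final flow is at least $h_n$.
\end{lemma}

\begin{proof}
Let $y$ be the first index with $p'_y\ge p_y$. Put $r=p_y-h_y$ and
$r'=p'_y-h'_y$. Since $p'_{y-1}<p_{y-1}$,
\[
r'\le R_y(p'_{y-1}+1)\le R_y(p_{y-1})\le r.
\]
Hence $h=p_y-r'$ satisfies $h_y\le h\le h'_y$. Use the primed states before
$y$, the state $(p_y,h)$ at $y$, and the unprimed states after $y$. Step $y$
uses the same point of $\Gamma_y$ as the primed path, and it obeys
\eqref{path} because $h\le h'_y$. Step $y+1$, if there is one, uses the same
point of $\Gamma_{y+1}$ as the unprimed path, and it obeys \eqref{path}
because $h\ge h_y$.
\end{proof}

\section{Fluctuations of the maximal mass}\label{flucsec}

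Call an exponent $\chi$ \emph{admissible} if the event
$\{\abs{K_n-\rho n}\le n^\chi\}$ is likely. The goal of this section is the
following proposition.

\begin{proposition}\label{Kprop}
Every $\chi>1/2$ is admissible.
\end{proposition}

The exponent $1$ is admissible. For the rest of the section fix an
admissible $\chi\in(1/2,1]$, which we set out to improve.

\subsection{Steering}

Define the \emph{velocity} of a path by
\[
v_x=h_x+\fl{(1-\rho)x}.
\]
The increment $v_y-v_x$ differs by less than $1$ from the mass on $(x,y]$
minus $\rho(y-x)$. So a path can lose velocity at will, but it cannot gain
much.

\begin{lemma}\label{regular}
Let $0\le b-a\le t$ and fix a state $z$. The following statements are
likely at scale $t$.

{\rm(i)} Every path on $[a,b]$ from $z$ with drop at most $t^2$ satisfies
$v_y\le v_x+2t^\chi$ for all $a\le x\le y\le b$.

{\rm(ii)} Every optimal path on $[a,b]$ from $z$ satisfies
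$\abs{v_x-v_a}\le4t^\chi$ for all $x\in[a,b]$.
\end{lemma}

\begin{proof}
The bijection in the proof of Lemma \ref{shear} preserves increments of $h$
when $\eta\equiv1$, so we may take $z=(0,0)$. For $x\le y$ in $[a,b]$ and a
state $z'$, the bound $\abs{K_{x,y}(z')-\rho(y-x)}\le t^\chi$ is trivial if
$y-x\le t^\chi$. Otherwise it is likely at scale $t$, by admissibility and
Lemma \ref{shear}. Impose it for all $x\le y$ and all $z'$ in the box of
\eqref{box}. Together with \eqref{box} this gives (i). It also gives
$v_b\ge v_a-2t^\chi$ for an optimal path. By (i), such a path has
$v_b-2t^\chi\le v_x\le v_a+2t^\chi$, and (ii) follows.
\end{proof}

In the remainder of this section states are written as pairs $(p,v)$ of
position and velocity. Motion at a constant integer velocity is described by
\[
\Phi_{a,a}(p,v)=p,\qquad
\Phi_{a,x}(p,v)=R_x\bigl(\Phi_{a,x-1}(p,v)\bigr)+v-\fl{(1-\rho)x}.
\]
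This is a sequence of type \eqref{coast}, nondecreasing in $p$ and $v$. If a
path satisfies $v^-\le v_x\le v^+$ on $(a,b]$ for integers $v^\pm$, then by
\eqref{compare}
\begin{equation}\label{trap}
\Phi_{a,b}(p_a,v^-)\le p_b\le\Phi_{a,b}(p_a+1,v^++1).
\end{equation}

Take $n$ large and introduce the scales
\[
m=\ce{n^{3/4}},\qquad M=\ce{m^\chi},\qquad N=\ce{4n^\chi}.
\]
For $0\le b\le n$ let $U_b(p,v)$ be the largest final velocity of a path on
$[b,n]$ from $(p,v)$. The difference $U_b(p,v)-v$ is the maximal mass from
this state plus a constant. By Lemma \ref{shear}, for fixed $i,j\in\Z$,
\begin{equation}\label{Ushift}
\bigl(U_b(p+i,v+j)-j\bigr)_{p,v\in\Z}
\overset{d}{=}\bigl(U_b(p,v)\bigr)_{p,v\in\Z}.
\end{equation}
The field $U_b$ is independent of $\cF_b$. The next lemma trades a lag in
position for a surplus in velocity.

\begin{lemma}\label{overtake}
Fix $b\in[0,n]$ and two states with $0<p-p'\le25Mm$ and $v'\ge v+34M$. Then
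it is likely that $U_b(p',v')\ge U_b(p,v)$.
\end{lemma}

\begin{proof}
Let $b'=(b+m)\wedge n$. Take an optimal path $(p_x,v_x)$ on $[b,n]$ from
$(p,v)$ and an optimal path $(p'_x,v'_x)$ on $[b,b']$ from $(p',v')$. The
first has drop at most $n\le m^2$. By Lemma \ref{regular} with $t=m$, it is
likely that
\[
v_x\le v+2M\quad\text{and}\quad v'_x\ge v+30M\qquad\text{for $x\in[b,b']$.}
\]
If $b'=n$ this is enough. Otherwise $b'=b+m$, and \eqref{trap} gives
\[
p'_{b'}-p_{b'}\ge\Phi_{b,b'}(p',v+30M)-\Phi_{b,b'}(p+1,v+3M).
\]
By Lemma \ref{gap} with $t=m$, $W=27Mm$ and $s=Mm$, it is likely that the
right-hand side is at least $p'-p-1+26Mm\ge0$. Lemma \ref{splice} now
applies.
\end{proof}

Fix a block $(a,b]\subseteq(0,n]$ with $1\le b-a\le m$. Replace the
staircases in the block by independent copies, and put a hat on the objects
of the new system. Let $A$ be the set of endpoints of the paths on $[0,b]$
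from $(0,0)$. Let $B\subseteq A$ be the set of endpoints of those paths that
satisfy $\abs{v_x}\le N$ throughout. Positions will be measured from the
reference sequence $o_x=\Phi_{0,x}(0,0)$. Note that $\wh o_a=o_a$.

\begin{lemma}\label{imitate}
It is likely that $B$ has at most $Cn^3$ elements and that for every
$(p,v)\in B$ there exists $(p',v')\in\wh A$ with
\[
\abs{(p'-\wh o_b)-(p-o_b)}\le12Mm\quad\text{and}\quad v'\ge v-6M.
\]
\end{lemma}

\begin{proof}
We begin with the likely events on which we work. Apply \eqref{trap}, and
Lemma \ref{gap} with $t=n$ and $s=W=2nN$. It is likely that every path on
$[0,b]$ from $(0,0)$ with $\abs{v_x}\le N$ throughout satisfies
\begin{equation}\label{tube}
\abs{p_x-o_x}\le4nN\qquad\text{for all $x\in[0,b]$.}
\end{equation}
This bounds the size of $B$.

Put $k=b-a$ and let $Q$ be the $\cF_a$-measurable set of states $(p,v)$ with
$\abs{p-o_a}\le5nN$ and $\abs v\le2N$. Condition on $\cF_a$ and apply Lemma
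\ref{gap} with $t=m$, $W=7nN$ and $s=Mm$. Here
\[
\frac{s^2}{tW}\ge c\,\frac{m^{1+2\chi}}{n^{1+\chi}}\ge c\,n^{(2\chi-1)/4},
\]
which is a positive power of $n$ because $\chi>1/2$. So it is likely that
\begin{equation}\label{linear}
\abs{\Phi_{a,b}(p,v)-o_b-(p-o_a)-kv}\le Mm\qquad\text{for all $(p,v)\in Q$.}
\end{equation}
It is also likely that the statements of Lemma \ref{regular} hold on $[a,b]$
with $t=m$ for all initial states in $Q$. We impose these statements and
\eqref{linear} in both the original and the new system.

Now take a path on $[0,b]$ from $(0,0)$ with $\abs{v_x}\le N$ throughout.
Its drop on $[a,b]$ is at most $2N+m\le m^2$. By Lemma \ref{regular}(i),
\[
v_b-2M\le v_x\le v_a+2M\qquad\text{for $x\in[a,b]$.}
\]
By \eqref{tube} and since $4M+1\le N$ for large $n$, all the states to which
we apply \eqref{linear} below belong to $Q$. From \eqref{trap} and
\eqref{linear}, the displacement $D=(p_b-o_b)-(p_a-o_a)$ satisfies
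\[
kv_b-3Mm\le D\le kv_a+5Mm.
\]
Define $u=v_a\wedge\ce{(D+3Mm)/k}$. Then
\begin{equation}\label{uchoice}
v_a\wedge v_b\le u\le v_a\quad\text{and}\quad\abs{ku-D}\le5Mm.
\end{equation}
In particular $\abs u\le N$ and $u\ge v_b-2M$.

In the new system take an optimal path on $[a,b]$ from $(p_a,u)$, and let
$(p',v')$ be its endpoint. Raising its initial velocity from $u$ to $v_a$
only relaxes \eqref{path}. Hence it can be attached to the part of the
original path on $[0,a]$, and $(p',v')\in\wh A$. By Lemma \ref{regular}(ii)
its velocities on $(a,b]$ are within $4M$ of $u$. Thus $v'\ge v_b-6M$, and
\eqref{trap} and \eqref{linear} give
\[
\abs{(p'-\wh o_b)-(p_a-o_a)-ku}\le7Mm.
\]
Combine this with \eqref{uchoice}.
\end{proof}

\subsection{The block martingale}

We do not claim that resampling a block changes $K_n$ only a little. The
comparison is made after the sites beyond the block have been sheared. By
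\eqref{Ushift} the shear changes conditional expectations by a known
constant.

\begin{lemma}\label{increment}
The increment $J=\bE[K_n\mid\cF_b]-\bE[K_n\mid\cF_a]$ satisfies
\[
\bE\bigl[(\abs J-40M)^+\bigr]\le Ce^{-n^c}.
\]
\end{lemma}

\begin{proof}
Let $U=U_0(0,0)$. It differs from $K_n$ by a constant, and $\abs U\le n$.
The two systems share the field $U_b$, and
\[
U=\max_{z\in A}U_b(z),\qquad \wh U=\max_{z\in\wh A}U_b(z).
\]
Let $\cG$ be generated by $\cF_b$ and the new staircases. Define the
$\cG$-measurable vector
\[
w=(\wh o_b-o_b+13Mm,\;-40M),
\]
and set
\[
\wt U_b(z)=U_b(z+w)+40M,\qquad \wt U=\max_{z\in A}\wt U_b(z).
\]
By \eqref{Ushift}, the field $\wt U_b$ is independent of $\cG$ and has the
law of $U_b$. Therefore $\abs{\wt U}\le n$ almost surely and
$\bE[\wt U\mid\cG]=\bE[U\mid\cG]$. By Lemma \ref{regular}(ii) with $t=n$, it
is likely that the maximum of $U_b$ over $A$ is attained in $B$. Since $A$
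and $B$ are $\cG$-measurable, the same is true of $\wt U_b$.

On the event of Lemma \ref{imitate}, choose for each $z\in B$ a point
$z'\in\wh A$ as in that lemma, in a $\cG$-measurable way. The position of
$z+w$ exceeds that of $z'$ by an amount between $Mm$ and $25Mm$. The
velocity of $z'$ exceeds that of $z+w$ by at least $34M$. Condition on $\cG$
and apply Lemma \ref{overtake} to these at most $Cn^3$ pairs. It is likely
that $U_b(z+w)\le U_b(z')\le\wh U$ for all $z\in B$. Hence it is likely that
$\wt U\le\wh U+40M$.

Both variables are bounded by $n$. By Jensen's inequality the variable
$G=\bE[U-\wh U\mid\cG]=\bE[\wt U-\wh U\mid\cG]$ satisfies
$\bE[(G-40M)^+]\le Ce^{-n^c}$. Exchanging the two copies of the block shows
that $G$ and $-G$ have the same law. Finally $J=\bE[G\mid\cF_b]$, and
Jensen's inequality applies once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Kprop}]
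Let $\frac18+\frac34\chi<\chi'<1$. Divide $(0,n]$ into at most $2n^{1/4}$
blocks of length at most $m$. Then $K_n-\bE K_n=\sum_iJ_i$, where the $J_i$
are the martingale increments of Lemma \ref{increment}. Replace $J_i$ by
$(J_i\wedge40M)\vee(-40M)$ and subtract the conditional mean given the
earlier blocks. This produces martingale increments $J'_i$ with
$\abs{J'_i}\le80M$ and $\bE\abs{J_i-J'_i}\le Ce^{-n^c}$. We have
$n^{1/8}M\le Cn^{1/8+3\chi/4}$. By the Azuma--Hoeffding inequality for
$\sum J'_i$ and Markov's inequality for the remainder,
\begin{equation}\label{conc}
\text{it is likely that }\ \abs{K_n-\bE K_n}\le n^{\chi'}.
\end{equation}

It remains to locate the mean. We use a doubling argument of the kind
familiar from first-passage percolation \cite{Kesten,Alexander}. An optimal
path on $[0,2n]$ from $(0,0)$ has drop at most $2n\le n^2$. By \eqref{box}
it is likely that
\[
K_{2n}\le K_n+\max_zK_{n,2n}(z),
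\]
where $z$ ranges over a deterministic set of at most $Cn^5$ states. By Lemma
\ref{shear} and \eqref{conc}, it is likely that the maximum is at most
$\bE K_n+n^{\chi'}$. So $\bE K_{2n}\le2\bE K_n+Cn^{\chi'}$ for all $n$.
Iterate this along $2^jn$ and recall \eqref{defrho}:
\[
0\le\rho-\frac{\bE K_n}n\le C\sum_{j\ge0}(2^jn)^{\chi'-1}\le Cn^{\chi'-1}.
\]

Since $\chi'$ was arbitrary, every exponent above $\frac18+\frac34\chi$ is
admissible. The infimum $\chi_0$ of the admissible exponents in $(1/2,1]$
therefore satisfies $\chi_0\le\frac18+\frac34\chi_0$. Thus $\chi_0=1/2$.
\end{proof}

From now on Lemma \ref{regular} is available for every $\chi\in(1/2,1]$.

\section{Density and avalanches in the stationary state}\label{denssec}

We return to the particle system and prove Theorems \ref{densthm} and
\ref{avthm}. States are again pairs $(p,h)$.

Label the particles. Stabilize by always reading at the leftmost site with
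an active particle, and let the particle with the lowest label there carry
out the instruction. The direction of each jump is then a fair coin flip,
independent of the past. So each particle traces an initial piece of a
simple random walk. Such a walk stays in $V$ for $n^{2+\e}/2$ steps with
probability at most $Ce^{-cn^\e}$. Consequently, for $\e>0$ and any
configuration with at most $2n$ particles,
\begin{equation}\label{jumps}
\text{it is likely that the stabilization makes at most $n^{3+\e}$ jumps.}
\end{equation}

\begin{lemma}\label{upper}
Let $\e>0$ and let $\eta$ be an active configuration with at most $2n$
particles. It is likely that $(\St\eta)(I)\le\rho\abs I+n^{1/2+\e}$ for all
intervals $I\subseteq V$.
\end{lemma}

\begin{proof}
By Lemma \ref{least} the true jump counts define an $\eta$-path on $[0,n]$,
whose mass on $(a,b]$ is $(\St\eta)((a,b])$. By \eqref{jumps} it is likely
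that all its states lie in $[-n^4,n^4]^2$. Then $(\St\eta)((a,b])$ is at
most the maximum of $K^\eta_{a,b}$ over this square. If $b-a\ge n^{1/2}$,
use Lemma \ref{shear}, Proposition \ref{Kprop} and a union bound. For
shorter intervals the claim is trivial.
\end{proof}

\begin{lemma}\label{lower}
Let $\e>0$. It is likely that $(\St\one)(V)\ge\rho n-n^{1/2+\e}$.
\end{lemma}

\begin{proof}
Take $\chi\in(1/2,1)$ with $\chi<1/2+\e$, and put
\[
N=\ce{4n^\chi},\qquad H=\ce{(1-\rho)(n+1)/2}+2N.
\]
Consider an optimal path on $[0,n]$ from $(p_0,h_0)=(H,H)$. By Lemma
\ref{regular}(ii) it is likely that $v_x\ge H-N$ for all $x$. Then
$p_x\ge\Phi_{0,x}(H,H-N)$ by \eqref{trap}. Compare this sequence with the
zero sequence in Lemma \ref{gap}. For $1\le x\le n$ the centering
\[
Y_x=H+\sum_{y=1}^x\bigl(H-N-\fl{(1-\rho)y}\bigr)
\]
satisfies $xN\le Y_x\le2xH$. With $t=x$, $W=2xH$ and $s=xN$ we get
\[
\bP\{\Phi_{0,x}(H,H-N)<0\}\le2e^{-cN^2/H}\le2e^{-cn^{2\chi-1}}.
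\]
Hence it is likely that $p_x\ge0$ for all $x\in[0,n]$.

On this event the points $(\ell_x,r_x)=q_x$ of \eqref{path} form a stable
family for $\one$. Indeed $\ell_x=p_{x-1}\ge0$, the initial state agrees
with the convention $r_0=0$, and replacing $p_n$ by $\ell_{n+1}=0$ only
lowers the left-hand side of \eqref{stable} at $x=n$. By Lemma \ref{least},
at most $\ell_1=H$ particles leave $V$ through the left end. By reflection
symmetry the same bound is likely at the right end. So it is likely that at
least $n-2H\ge\rho n-Cn^\chi$ particles remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{densthm}]
Lemmas \ref{upper} and \ref{lower} prove part (a) with $\rho$ in place of
$\rho_c$. Then \eqref{density} forces $\rho=\rho_c$.

For part (b) we use the transfer argument of \cite[Section~3]{JJM}. Let
$\sigma=\St\one$, with jump counts $(\ell_x,r_x)$, and let $I=[a,b]$.
Consider the system on $I$ alone, with the same stacks and with initial
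configuration $\one+r_{a-1}\delta_a+\ell_{b+1}\delta_b$. The family
$(\ell_x,r_x)_{x\in I}$ is stable for it. It is the least such family,
because a smaller one could be substituted into $(\ell_x,r_x)_{x\in V}$
without violating \eqref{stable}. By Lemma \ref{least}, the system on $I$
stabilizes to the restriction of $\sigma$.

For deterministic $i,j\ge0$, the stabilization on $I$ of
$\one+i\delta_a+j\delta_b$ has law $\pi_m$, by \eqref{exact}. By
\eqref{jumps} it is likely that $r_{a-1}$ and $\ell_{b+1}$ are at most
$n^4$. Apply part (a) with a union bound over $0\le i,j\le n^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{avthm}]
We argue as in \cite[Theorem~1.2]{JJM}. Let $I$ be the set of $2m-1$ sites
at distance less than $m$ from $\ce{n/2}$. Both neighbors of $I$ lie in $V$.
Run the stationary chain with central driving for $t=\fl{m^{1/2+\e}/2}$
steps. If none of the $t$ avalanches reaches distance $m$, then no particle
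leaves $I$ and
\[
\sigma_t(I)-\sigma_0(I)=t>2(2m)^{1/2+\e/2},
\]
the inequality being valid for large $m$. Both configurations have law
$\pi_n$. By Theorem \ref{densthm}(b) this event has probability at most
$Cn^8e^{-m^c}$. That is at most $1/2$ when $n$ is large and $m$ exceeds a
suitable power of $\log n$. A union bound over the avalanches gives
$t\,\bP\{X_n\ge m\}\ge1/2$.
\end{proof}

\section{Convergence to equilibrium}\label{mixsec}

By the abelian property, $\sigma_t$ can be realized as the stabilization of
$\sigma_0+\delta_{d_1}+\dots+\delta_{d_t}$. We prove Theorem \ref{mixthm} by
showing that this configuration visits every site. That this suffices was
discovered in \cite{HJJM}. The next lemma is a form of their criterion.

\begin{lemma}\label{visitmix}
Let $\tau$ be a configuration, and let $\theta$ be the probability that it
fails to visit some site of $V$. Then the law of $\St\tau$ is within total
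variation distance $2n^3\theta$ of $\pi_n$.
\end{lemma}

\begin{proof}
Let $\bar\tau$ be $\tau$ with all particles woken. If $\tau$ visits every
site, then every particle of $\St\tau$ fell asleep during the stabilization,
so the jump counts of $\tau$ are stable for $\bar\tau$. By Lemma \ref{least}
and monotonicity they equal the jump counts of $\bar\tau$. Thus
$\bP\{\St\tau\ne\St\bar\tau\}\le\theta$.

Let $\eta\ge\bar\tau$ be active. Write $\nu_x$ for the law of
$\St(\eta+\delta_x)$, with the convention $\delta_0=\delta_{n+1}=0$. We
claim that
\begin{equation}\label{harm}
\norm{\nu_x-\tfrac12(\nu_{x-1}+\nu_{x+1})}\le\theta\qquad\text{for $x\in V$.}
\end{equation}
Let $y=x\pm1$ be the target of the first jump instruction at $x$. Delete
this instruction and those before it. The shortened stacks have the original
law and are independent of $y$. By adding the deleted jump, the stable
families for $\eta+\delta_y$ in the shortened stacks correspond to the
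stable families for $\eta+\delta_x$ with $(\ell_x,r_x)\ne(0,0)$. The
left-hand sides of \eqref{stable} are unchanged. So the two stabilizations
agree, unless that of $\eta+\delta_x$ makes no jump from $x$. In that case
$\eta(x)=0$ and no particle enters $x$. By monotonicity $\tau$ does not
visit $x$. This proves \eqref{harm}.

Apply the discrete maximum principle to $x\mapsto\nu_x(E)$ for each event
$E$. Since $\nu_0=\nu_{n+1}$, inequality \eqref{harm} gives
$\norm{\nu_x-\nu_0}\le x(n+1-x)\theta\le n^2\theta$. Now add one particle at
each site in turn. The laws of $\St\bar\tau$ and $\St(\bar\tau+\one)$ are
within distance $n^3\theta$, and the latter is $\pi_n$ by \eqref{exact}.
\end{proof}

For a configuration $\tau$ and $y\in V$ define the weighted excesses
\[
E^+_y(\tau)=\sum_{x=y+1}^n(n+1-x)(\tau(x)-\rho_c),\qquad
E^-_y(\tau)=\sum_{x=1}^{y-1}x(\tau(x)-\rho_c).
\]
Summation by parts gives
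\begin{equation}\label{parts}
E^+_y(\tau)=\sum_{k=y+1}^n\bigl[\tau((y,k])-\rho_c(k-y)\bigr],
\end{equation}
and similarly for $E^-_y$.

\begin{lemma}\label{visit}
Let $\kappa>0$ and let $\tau$ have at most $2n$ particles. Assume that
\begin{equation}\label{excess}
E^+_y(\tau)\vee E^-_y(\tau)\ge n^{3/2+2\kappa}
\end{equation}
for every $y\in V$ at which $\tau$ has no active particle. Then it is likely
that either $\tau$ visits every site, or
$(\St\tau)(I)>\rho_c\abs I+n^{1/2+\kappa}$ for some interval $I\subseteq V$.
\end{lemma}

\begin{proof}
Suppose that both alternatives fail, and that $y$ is not visited. Then
\eqref{excess} holds at $y$. By symmetry we may assume that it holds for
$E^+_y$. No particle jumps to or from $y$. Hence each right jump from a site
$x>y$ lowers $E^+_y$ by one, each left jump from such a site raises it by
one, and other jumps leave it unchanged. By \eqref{parts} the total
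displacement of the jumps from sites $x>y$ is
\[
E^+_y(\tau)-E^+_y(\St\tau)\ge n^{3/2+2\kappa}-n^{3/2+\kappa}\ge n^{3/2+\kappa}
\]
for large $n$. For fixed $y$ the successive directions of these jumps are
fair coin flips. By \eqref{jumps} it is likely that there are at most
$n^{3+\kappa}$ of them. A simple random walk reaches height
$n^{3/2+\kappa}$ within $n^{3+\kappa}$ steps with probability at most
$e^{-n^\kappa/2}$. Sum over $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixthm}]
We may assume $\e<1/2$. Put $\kappa=\e/4$.

(a) Let $\sigma_0$ have law $\pi_n$ and put $t_0=\ce{n^{1/2+3\kappa}}$.
Under either driving it is likely that at least $t_0$ of $d_1,\dots,d_t$ lie
between $n/4$ and $3n/4$. Condition on such a driving sequence. Let $\tau$
consist of $\sigma_0$ and the first $t_0$ of these particles. Both
$\sigma_0$ and $\St\tau$ have law $\pi_n$. By Theorem \ref{densthm}(b), it
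is likely that both hold $\rho_c\abs I$ particles in every interval $I$, up
to an error $n^{1/2+\kappa}$. (This is trivial when $\abs I\le n^{1/2}$.)

If none of the $t_0$ particles was added at $y$, then at least half of them
lie on one side of $y$. Each of these contributes at least $n/4$ to the
excess on that side. By \eqref{parts},
\[
E^+_y(\tau)\vee E^-_y(\tau)\ge t_0n/8-n^{3/2+\kappa}\ge n^{3/2+2\kappa}.
\]
Lemma \ref{visit}, applied conditionally on $\sigma_0$, shows that $\tau$ is
likely to visit every site. By monotonicity so is
$\sigma_0+\delta_{d_1}+\dots+\delta_{d_t}$. Apply Lemma \ref{visitmix}
conditionally on $\sigma_0$ and the driving, and then average. Convexity of
the total variation distance gives part (a).

(b) Let $t\ge t_0=\ce{\rho_cn+n^{1/2+\e}}$ and
$\tau=\delta_{d_1}+\dots+\delta_{d_{t_0}}$. Under central driving and for
$y\ne\ce{n/2}$, the excess on the side of $y$ that contains the center is at
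least
\[
\tfrac12t_0n-\tfrac12\rho_cn^2\ge\tfrac12n^{3/2+\e}.
\]
Under uniform driving and for $y\le(n+1)/2$,
\[
\bE[E^+_y(\tau)]=\Bigl(\frac{t_0}n-\rho_c\Bigr)\binom{n-y+1}2
\ge\tfrac19n^{3/2+\e}.
\]
Up to a constant, $E^+_y(\tau)$ is a sum of $t_0\le2n$ independent variables
with values between $0$ and $n$. By Hoeffding's inequality it is likely to
be at least half its mean. For $y>(n+1)/2$ use $E^-_y$ instead. In both
cases \eqref{excess} is likely.

The configuration $\tau$ is active, so Lemma \ref{upper} excludes the second
alternative of Lemma \ref{visit}. Hence $\tau$ is likely to visit every
site. By monotonicity so is $\sigma_0+\delta_{d_1}+\dots+\delta_{d_t}$,
whatever $\sigma_0$ is. Lemma \ref{visitmix} gives the first claim.

For the second claim start from the empty configuration. Then
$\sigma_t(V)\le t\le\rho_cn-n^{1/2+\e}$. By Theorem \ref{densthm}(a), applied
with $\e/2$, configurations with so few particles have $\pi_n$-probability
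at most $Ce^{-n^c}$.
\end{proof}

\end{document}
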